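\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\IP{\mathbb P}\def\IE{\mathbb E}\def\IR{\mathbb R}\def\IZ{\mathbb Z}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cM{\mathcal M}
\def\ve{\varepsilon}\def\wt{\widetilde}

\begin{document}

\begin{center}
{\bf ON THE FORMATION OF MACROSCOPIC DROPLETS\\ FOR THE GAUSSIAN FREE FIELD}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We condition a supercritical level set of the Gaussian free field on $\IZ^d$ so that an atypically small fraction of a large box is connected to the boundary of the box of twice the size. For $d\ge7$ we prove that a macroscopic droplet forms when this fraction is close to zero. The cluster of the boundary then has vanishing density on an inner box, where the field is driven to the critical level. No droplet forms when the fraction is close to its typical value. The main input is the near-critical bound $\theta(h)\ge c\,(h_*-h)^{(d+2)/(d-2)}$ on the density of the infinite cluster. The exponent available in the literature exceeds $2$ in every dimension, and $2$ is the threshold: the minimizers of the underlying variational problem develop a dead core if and only if $\theta^{-1/2}$ is integrable at the critical point. This criterion also applies to random interlacements, where it answers a question of Sznitman. For interlacements, and for the free field when $d\le6$, we do not determine whether it is met.
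\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

When supercritical Bernoulli percolation is forced to have too few sites of a large box in its infinite cluster, it expels the cluster from a macroscopic region, the Wulff droplet. We refer to \cite{Cerf}, and to \cite{Bod} for the Ising model. The level sets of the Gaussian free field and the vacant set of random interlacements have another option. Their long range dependence lets them thin out the cluster smoothly over the whole box, at a cost given by a Dirichlet energy. Whether droplets nevertheless form is a question that runs through the articles \cite{SzBulk}, \cite{SzC1}, \cite{SzExcess}, \cite{SzBubble} of Sznitman, and is left open there. We show that they do for the Gaussian free field in all dimensions $d\ge7$.

\medskip
Let $\phi$ be the Gaussian free field on $\IZ^d$, $d\ge3$. We write $\cC^h_\infty$ for the set of sites in an infinite cluster of $\{\phi\ge h\}$, and
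\begin{equation}\label{0.1}
\theta(h)=\IP[0\in\cC^h_\infty],\qquad h_*=\sup\{h:\theta(h)>0\}.
\end{equation}
The critical level $h_*$ is finite, see \cite{RS}. The function $\theta$ is continuous away from $h_*$, see for instance \cite{PS}. We fix $h<h_*$ and set $D=[-1,1]^d$ and $D_N=(ND)\cap\IZ^d$. With $S_r$ the sphere of radius $r$ for the supremum norm, $\cC_N$ denotes the connected component of $S_{2N}$ in $\{\phi\ge h\}\cup S_{2N}$. The event of interest is
\begin{equation}\label{0.2}
\cA_N=\big\{|D_N\cap\cC_N|\le\rho\,|D_N|\big\},\quad\text{where }0<\rho<\theta(h).
\end{equation}
In the language of \cite{SzBubble}, a fraction at least $\nu=1-\rho$ of the box is disconnected. The associated variational problem is
\begin{equation}\label{0.3}
J(\rho)=\min\Big\{\cE(f):\ f\in D^1(\IR^d),\ f\ge0,\ \int_D\eta(f)\,dz\le\rho\,|D|\Big\},
\end{equation}
where $\cE(f)=\frac1{4d}\int_{\IR^d}|\nabla f|^2dz$, the space $D^1(\IR^d)$ is recalled in Section 1, and
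\begin{equation}\label{0.4}
b=h_*-h,\qquad\eta(s)=\theta(h+s)\,1\{s<b\}.
\end{equation}
One should think of $h+f(\cdot/N)$ as a local level. For random interlacements at level $u<u_*$ one takes instead
\begin{equation}\label{0.5}
b=\sqrt{u_*}-\sqrt u,\qquad\eta(s)=\theta^{\rm RI}\big((\sqrt u+s)^2\big)\,1\{s<b\},
\end{equation}
with $\theta^{\rm RI}$ the density of the infinite vacant cluster. The analogue of $\cA_N$ then has probability $\exp\{-(2J(\rho)+o(1))N^{d-2}\}$. This follows from the upper bound of \cite{SzBubble}, the lower bound of \cite{SzBulk}, \cite{SzC1}, and the equality of critical parameters in \cite{DGRST}. A droplet corresponds to a {\it dead core}, that is, a set of positive measure on which a minimizer of (\ref{0.3}) equals $b$. For interlacements there is no dead core when the excess is small, see \cite{SzC1}, \cite{GRS}.

\medskip
Our main result is Theorem \ref{theo5.3}. It states that when $d\ge7$ and $r<1$, then for all small enough $\rho>0$, in probability under $\IP[\,\cdot\,|\,\cA_N]$,
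\begin{equation}\label{0.6}
\frac{|\cC_N\cap rND|}{N^d}\longrightarrow0\qquad\text{and}\qquad\frac1{|rD|}\int_{rD}\phi(\lfloor Nz\rfloor)\,dz\longrightarrow-(h_*-h).
\end{equation}
So the positive fraction $\rho$ of sites that remain connected is pushed into a layer along the boundary of the box, and the bulk is brought to the critical level. In contrast, when $\rho$ is close to $\theta(h)$, the set $\cC_N$ keeps a positive density in every macroscopic cube.

\medskip
The obstacle to (\ref{0.6}) is that it depends on the behavior of $\theta$ near $h_*$. Theorem \ref{theo4.2} makes this precise. With no regularity assumption on $\eta$, dead cores occur for small $\rho$ if
\begin{equation}\label{0.7}
\int_0^b\eta(s)^{-1/2}\,ds<\infty,
\end{equation}
and they never occur otherwise. In the case (\ref{0.5}), the sufficiency of (\ref{0.7}) is the question raised in Remark 5.2~3) of \cite{SzBubble}, by analogy with the criterion for semilinear equations in \cite{Vaz}, \cite{PuSe}.

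If $\theta(h)$ behaves like $(h_*-h)^\beta$, droplets thus form exactly when $\beta<2$. One expects $\beta=1$, as on the cable graph, see \cite{DPR}. Muirhead \cite{Mui} proved that $\theta(h)\ge c\,(h_*-h)^\beta$ for every $\beta>2(d-1)/(d-2)$, which misses the threshold in all dimensions. We show in Theorem \ref{theo3.2} that
\begin{equation}\label{0.8}
\theta(h)\ge c\,(h_*-h)^{\frac{d+2}{d-2}},\quad\text{for }h_*-1\le h<h_*.
\end{equation}
This exponent is smaller than $2$ precisely above the upper critical dimension $6$, and it tends to the mean-field value $1$ as $d\to\infty$.

\medskip
The bound (\ref{0.8}) comes from Theorem \ref{theo3.1}, which is the central estimate of this article. It is an inequality of OSSS type, see \cite{OSSS}, for the massless field. If an increasing event of $\{\phi\ge h\}$ has probability $p(h)$, and is determined by an exploration that looks at each site with probability at most $\delta$, then
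\begin{equation}\label{0.9}
p(h)\big(1-p(h)\big)\le c\,\delta^{\frac{d-2}{d+2}}\,|p'(h)|.
\end{equation}
As in the work of Duminil-Copin, Raoufi and Tassion \cite{DRT}, we resample the explored values one at a time. For the massless field a single resampling shifts the field by a non-summable function, and this blocks a direct use of \cite{DRT}, see the discussion in Section 1.2 of \cite{DGRS}. As in \cite{Mui}, we therefore first resample at once everything above a scale $\ell$, at a cost $\ell^{1-d/2}$. In \cite{Mui} an explored site then forces whole boxes to be revealed. Here we choose the decomposition so that the remaining field is {\it screened} at distance $\ell$, uniformly in the explored set. An explored site then only costs $\ell^2$, and balancing $\ell^{1-d/2}$ against $\ell^2\delta$ gives (\ref{0.9}).

\medskip
To pass from minimizers to the field we need Theorem \ref{theo5.2}. It shows, for all $d\ge3$, that $\IP[\cA_N]=\exp\{-(J(\rho)+o(1))N^{d-2}\}$, as predicted in the introduction of \cite{SzBubble}, and that the conditioned field and cluster are described by a minimizer. Gaussian isoperimetry reduces this to a deterministic statement, in which the bubbles of \cite{SzBubble} are handled by a truncation.

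\medskip
The article is arranged as follows. Section 1 fixes notation and states the results we quote. Section 2 bounds the screened Green function. Section 3 proves (\ref{0.9}) and (\ref{0.8}). Section 4 treats the variational problem. Section 5 deals with the conditioned field and proves (\ref{0.6}). What remains open is collected in Remark \ref{rem5.4}.

\medskip
The letters $c,c'$ stand for positive constants that depend only on $d$ and may vary from line to line. In Section 4 the letter $C$ stands for positive constants whose dependence is specified there.

\section{Notation and useful results}

This section gathers notation and known facts on the simple random walk, on Gaussian measures, and on the supercritical phase.

\medskip
On $\IZ^d$ we write $|\cdot|$ for the supremum norm and $B(x,r)$ for the corresponding closed balls. Distances and diameters refer to this norm. We let $P$ be the transition operator of the simple random walk, $\Delta=P-{\rm Id}$, and $g$ the Green function, which is the covariance of $\phi$. From $g(x,y)\le c\,(1+|x-y|)^{2-d}$ one has
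\begin{equation}\label{1.1}
\sum_{z\in B(y,r)}g(x,z)\le c\,r^2,\quad\text{for all }x,y\text{ and }r\ge1.
\end{equation}
The walk started at $y$ leaves $B(y,r)$ through a given site with probability at most $c\,r^{1-d}$. This follows by comparison with the hitting distribution of a hyperplane, see Section 8.1 of \cite{LaLi}.

For $F:\IZ^d\to\IR$ we set $\nabla_iF(x)=F(x+e_i)-F(x)$ and
\begin{equation}\label{1.2}
I(F)=\frac1{4d}\sum_{x,i}\nabla_iF(x)^2,\qquad[F]_N(z)=F(\lfloor Nz\rfloor),\ z\in\IR^d.
\end{equation}
The Cameron--Martin space $\cH$ of $\phi$ is the completion of the finitely supported functions for the norm $\sqrt{2I}$. On $\cH$ one has the Sobolev inequality $\|F\|^2_{2d/(d-2)}\le c\,I(F)$. If $F$ has finite support and $\wt\IP$ is the law of $\phi-F$, then
\begin{equation}\label{1.3}
\text{under $\wt\IP$, $\log(d\wt\IP/d\IP)$ is Gaussian with mean $I(F)$ and variance $2I(F)$.}
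\end{equation}
The Gaussian isoperimetric inequality, see \cite{Bor}, \cite{Led}, implies that for Borel sets $\cG,\cB\subseteq\IR^{\IZ^d}$ with $\IP[\cG]\ge\frac12$,
\begin{equation}\label{1.4}
\IP[\cB]\le\exp\big\{-\inf\{I(F):\ F\in\cH,\ (\cG-F)\cap\cB\ne\emptyset\}\big\}.
\end{equation}

Let ${\rm Exist}(x,R,a)$ be the event that $\{\phi\ge a\}\cap B(x,R)$ has a cluster of diameter at least $R/5$. Let ${\rm Unique}(x,R,a)$ be the event that all its clusters of diameter at least $R/10$ are connected to each other in $\{\phi\ge a\}\cap B(x,2R)$. By Theorem 1.1 of \cite{DGRS},
\begin{equation}\label{1.5}
\begin{array}{l}
\text{for each $a<h_*$, the probability that one of these two events fails}\\
\text{decays at least like a stretched exponential in $R$.}
\end{array}
\end{equation}

The space $D^1(\IR^d)$ consists of the $f\in L^{2d/(d-2)}(\IR^d)$ with $\cE(f)<\infty$. On it one has $\|f\|^2_{2d/(d-2)}\le c\,\cE(f)$, and $C^\infty_c$ is dense. A sequence of bounded energy has a subsequence that converges a.e., and $\cE$ is lower semicontinuous along it. We refer to Chapter 8 of \cite{LiLo}. We write $|A|$ for the cardinality of $A\subseteq\IZ^d$, and also for the Lebesgue measure of $A\subseteq\IR^d$.

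\section{The screened Green function}

Here we split the covariance of the field in two. One part has small variance. The other part is summable, and remains so when we condition on the values in an arbitrary finite set. This uniformity in the set is what Section 3 requires.

\medskip
Given an integer $\ell\ge1$, we pave $\IZ^d$ with the boxes $\ell z+[0,\ell)^d$, $z\in\IZ^d$. Let $\Pi$ be the operator that replaces a function by its average on each box. It is an orthogonal projection in $\ell^2(\IZ^d)$. We set
\begin{equation}\label{2.1}
A=-\Delta+\ell^{-2}\,\Pi.
\end{equation}
Operators of this kind are familiar from block spin renormalization, see \cite{Bal}. The Poincar\'e inequality in each box gives $\|F-\Pi F\|_2^2\le c\,\ell^2\langle F,-\Delta F\rangle$, so that
\begin{equation}\label{2.2}
c\,\ell^{-2}\|F\|_2^2\le\langle F,AF\rangle\le3\,\|F\|_2^2.
\end{equation}
For finite $W$, let $K_W$ be the inverse of the compression of $A$ to $\ell^2(\IZ^d\setminus W)$, extended by zero. In other words, $w=K_Wq$ vanishes on $W$ and solves $Aw=q$ outside $W$. We write $K=K_\emptyset$.

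By the Schur complement formula, a Gaussian field with covariance $K$ has conditional covariance $K_W$ given its values on $W$. By (\ref{2.2}),
\begin{equation}\label{2.3}
K_W(x,x)\ge1/3,\quad\text{for }x\notin W.
\end{equation}
Since $A\ge-\Delta$, the kernel $g-K$ is positive semidefinite.

\begin{proposition}\label{prop2.1}
There is a function $k_\ell$ with $\sum_xk_\ell(x)\le c\,\ell^2$ such that
\begin{equation}\label{2.4}
|K_W(x,y)|\le k_\ell(x-y),\quad\text{for all finite $W$ and all $x,y$.}
\end{equation}
Moreover,
\begin{equation}\label{2.5}
g(x,x)-K(x,x)\le c\,\ell^{2-d},\quad\text{for all $x$.}
\end{equation}
\end{proposition}

\begin{proof}
We begin with a bound in $\ell^2$, obtained by the method of Combes and Thomas \cite{CT}. If $B,B'$ are finite sets at distance $R$, and $q$ is supported in $B'$, then
\begin{equation}\label{2.6}
\|1_B\,K_Wq\|_2\le c\,\ell^2e^{-c'R/\ell}\,\|q\|_2.
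\end{equation}
To see this, set $w=K_Wq$, $\omega(x)=\frac\mu\ell\min\{{\rm dist}(x,B'),R\}$ with $\mu\in(0,1]$, and $F=e^\omega w$. Then
\[
\langle F,q\rangle=\langle e^{2\omega}w,Aw\rangle=\sum_{x,y}A(x,y)\cosh\big(\omega(x)-\omega(y)\big)F(x)F(y).
\]
The increments of $\omega$ are at most $\mu/\ell$ between neighbors and at most $\mu$ within a box. Hence $\sum_y|A(x,y)|\,(\cosh(\omega(x)-\omega(y))-1)\le2\mu^2\ell^{-2}$ for all $x$, and
\[
\langle F,q\rangle\ge\langle F,AF\rangle-2\mu^2\ell^{-2}\|F\|_2^2.
\]
When $\mu$ is a small constant, (\ref{2.2}) yields $\|F\|_2\le c\,\ell^2\|q\|_2$, and (\ref{2.6}) follows.

Next comes a mean value inequality. For $w=K_Wq$ and any $y$,
\begin{equation}\label{2.7}
|w(y)|\le\sum_{z\in B(y,2\ell)}g(y,z)\,|q(z)|+c\,\ell^{-d}\sum_{z\in B(y,3\ell)}|w(z)|.
\end{equation}
Indeed, $w=Pw+q-\ell^{-2}\Pi w$ outside $W$, and $w=0$ on $W$. So the inequality $|w|\le P|w|+|q|+\ell^{-2}\Pi|w|$ holds on all of $\IZ^d$. Running the walk from $y$ until it leaves $B(y,r)$, we find
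\[
|w(y)|\le c\,r^{1-d}\sum_{|z-y|=r+1}|w(z)|+\sum_{z\in B(y,r)}g(y,z)\big(|q|+\ell^{-2}\Pi|w|\big)(z).
\]
We average over $\ell\le r<2\ell$. On $B(y,2\ell)$ one has $\Pi|w|\le\ell^{-d}\sum_{B(y,3\ell)}|w|$, and (\ref{1.1}) gives (\ref{2.7}).

We now apply (\ref{2.7}) twice. With $q=1_{\{x\}}$ it gives
\[
|K_W(y,x)|\le g(x,y)\,1\{|x-y|\le2\ell\}+c\,\ell^{-d}\sum_{z\in B(y,3\ell)}|K_W(z,x)|.
\]
By symmetry of $K_W$, the last sum equals $K_Wq(x)$ for some $q$ with $|q|\le1_{B(y,3\ell)}$. By (\ref{2.7}) at the point $x$, together with (\ref{1.1}), the Cauchy--Schwarz inequality and (\ref{2.6}),
\[
K_Wq(x)\le c\,\ell^2\,1\{|x-y|\le5\ell\}+c\,\ell^{-d/2}\|1_{B(x,3\ell)}K_Wq\|_2\le c\,\ell^2e^{-c'|x-y|/\ell}.
\]
This proves (\ref{2.4}) with $k_\ell(x)=g(0,x)1\{|x|\le2\ell\}+c\,\ell^{2-d}e^{-c'|x|/\ell}$.

Finally, $w=K(\cdot,x)$ is summable and $-\Delta w=1_{\{x\}}-\ell^{-2}\Pi w$. Pairing this equation with $g(x,\cdot)$ yields
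\[
g(x,x)-K(x,x)=\ell^{-2}\langle\Pi g(x,\cdot),w\rangle.
\]
By (\ref{1.1}) we have $\Pi g(x,\cdot)\le c\,\ell^{2-d}$, and by (\ref{2.4}) we have $\|w\|_1\le c\,\ell^2$. This proves (\ref{2.5}).
\end{proof}

\section{A variance inequality and the near-critical bound}

This section contains the central estimate, Theorem \ref{theo3.1}, and its consequence for the density of the infinite cluster, Theorem \ref{theo3.2}.

\medskip
An {\it exploration} of a finite set $\Lambda$ is a random list $x_1,\dots,x_\tau$ of distinct sites of $\Lambda$, built with the help of a variable $U$ independent of $\phi$. The event $\{\tau\ge t\}$ and the site $x_t$ are required to be measurable functions of $U,\phi(x_1),\dots,\phi(x_{t-1})$. The exploration {\it determines} an event if the indicator of this event is a function of $U,\phi(x_1),\dots,\phi(x_\tau)$. Its {\it revealment} is $\max_x\IP[x\in\{x_1,\dots,x_\tau\}]$. We set
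\begin{equation}\label{3.1}
\gamma=\frac{d-2}{d+2}.
\end{equation}

\begin{theorem}\label{theo3.1}
Let $E\subseteq\{0,1\}^\Lambda$ be increasing, and for $h\in\IR$ let $p(h)$ be the probability of the event $\{(1\{\phi(x)\ge h\})_{x\in\Lambda}\in E\}$. If this event is determined by an exploration with revealment at most $\delta>0$, then
\begin{equation}\label{3.2}
p(h)\big(1-p(h)\big)\le c\,\delta^\gamma\,|p'(h)|.
\end{equation}
\end{theorem}

\begin{proof}
We may assume $\delta\le1$, and we restrict all fields to $\Lambda$. Write $1_h(\phi)$ for the indicator of the event. Let $G$ be a smooth function on $\IR^\Lambda$, non-decreasing in each coordinate, with $G$ and $\nabla G$ bounded. Put $\iota(z)=\IE[\partial_zG(\phi)]\ge0$. We claim that for every $\ell\ge1$,
\begin{equation}\label{3.3}
{\rm Cov}\big(1_h(\phi),G(\phi)\big)\le c\,\big(\ell^{1-d/2}+\ell^2\delta\big)\sum_z\iota(z).
\end{equation}

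We use the rotation argument of Maurey and Pisier, see \cite{Pis}. Let $X,X',Y$ be independent centered Gaussian vectors, with $X'$ distributed as $X$, and $X+Y$ distributed as $\phi$. For each $\alpha$, the vector $X\cos\alpha+X'\sin\alpha+Y$ has the law of $\phi$ and is independent of its derivative in $\alpha$. This derivative has the law of $X$. Integrating over $0\le\alpha\le\pi/2$ gives
\begin{equation}\label{3.4}
\IE\big|G(X+Y)-G(X'+Y)\big|\le\sqrt{\pi/2}\ \sum_z{\rm Var}(X(z))^{1/2}\,\iota(z).
\end{equation}

Let $\chi,\chi'$ be centered Gaussian fields with covariance $g-K$, let $\psi$ be one with covariance $K$, and let $\zeta'_1,\zeta'_2,\dots$ be standard Gaussian variables. We take all of these and $U$ independent, and realize the field as $\phi=\chi+\psi$. We run the exploration on $\phi$, and after time $\tau$ we list the remaining sites in a fixed order. Set
\[
W_t=\{x_1,\dots,x_t\},\qquad\cF_t=\sigma\big(U,\chi,\psi(x_1),\dots,\psi(x_t)\big),\qquad\psi_t=\psi-\IE[\psi\,|\,\cF_t].
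\]
Both $x_t$ and $\{\tau\ge t\}$ are $\cF_{t-1}$-measurable, and so is the vector
\[
v_t=K_{W_{t-1}}(\cdot,x_t)\big/K_{W_{t-1}}(x_t,x_t)^{1/2}.
\]
Let $\zeta_t=\psi_{t-1}(x_t)/K_{W_{t-1}}(x_t,x_t)^{1/2}$. By Gaussian conditioning and induction on $t$,
\begin{equation}\label{3.5}
\psi_{t-1}=\zeta_tv_t+\psi_t,\qquad K_{W_{t-1}}=v_t\otimes v_t+K_{W_t}.
\end{equation}
Moreover, given $\cF_{t-1}$, the variable $\zeta_t$ is standard Gaussian, and $\psi_t$ is an independent centered Gaussian field with covariance $K_{W_t}$. We define the hybrid fields
\begin{equation}\label{3.6}
\Phi_t=\chi'+\sum_{s\le t}\zeta'_sv_s+\psi_t,\quad t\ge0.
\end{equation}
Given $\cF_t$, the field $\Phi_t$ is centered Gaussian with covariance
\[
(g-K)+\sum_{s\le t}v_s\otimes v_s+K_{W_t}=g.
\]
Hence $\Phi_\tau$ has the law of $\phi$ and is independent of $\cF_\tau$. Since $1_h(\phi)$ is $\cF_\tau$-measurable,
\begin{equation}\label{3.7}
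\begin{split}
{\rm Cov}\big(1_h(\phi),G(\phi)\big)&=\IE\big[1_h(\phi)\big(G(\phi)-G(\Phi_\tau)\big)\big]\\
&\le\IE|G(\phi)-G(\Phi_0)|+\sum_{t\ge1}\IE\big[1\{\tau\ge t\}\,|G(\Phi_{t-1})-G(\Phi_t)|\big].
\end{split}
\end{equation}

For the first term we apply (\ref{3.4}) with $X=\chi$, $X'=\chi'$, $Y=\psi$. By (\ref{2.5}) it is at most $c\,\ell^{1-d/2}\sum_z\iota(z)$.

For the $t$-th term of the sum we condition on $\cF_{t-1}$ and apply (\ref{3.4}) with
\[
X=\zeta_tv_t,\qquad X'=\zeta'_tv_t,\qquad Y=\chi'+\sum_{s<t}\zeta'_sv_s+\psi_t.
\]
The conditional law of $X+Y=\Phi_{t-1}$ is that of $\phi$, so the same deterministic numbers $\iota(z)$ appear. By (\ref{2.3}) and (\ref{2.4}) we have $|v_t(z)|\le\sqrt3\,k_\ell(z-x_t)$. The sum in (\ref{3.7}) is therefore at most
\[
c\sum_z\iota(z)\,\IE\Big[\sum_{t\le\tau}k_\ell(z-x_t)\Big]\le c\sum_z\iota(z)\sum_x\delta\,k_\ell(z-x)\le c\,\ell^2\delta\sum_z\iota(z).
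\]
This proves (\ref{3.3}).

We take $\ell=\lceil\delta^{-2/(d+2)}\rceil$, so that $\ell^{1-d/2}+\ell^2\delta\le5\delta^\gamma$. We take $G(\cdot)=\IE[1_h(\cdot+s\xi)]$, with $\xi$ a standard Gaussian vector, and let $s\downarrow0$. The covariance in (\ref{3.3}) tends to $p(h)(1-p(h))$. The sum $\sum_z\iota(z)$ equals $-\frac d{dh}\IE[1_h(\phi+s\xi)]$. It tends to $|p'(h)|$, because the gradient of the density of $\phi+s\xi$ converges in $L^1(\IR^\Lambda)$ to that of the non-degenerate Gaussian vector $\phi$. This proves (\ref{3.2}).
\end{proof}

\begin{theorem}\label{theo3.2}
For $d\ge3$ and $h<h'\le h_*$,
\begin{equation}\label{3.8}
\theta(h)-\theta(h')\ge c\,\IP[\phi(0)<h]\int_h^{h'}\theta(a)^{1-\gamma}\,da.
\end{equation}
In particular, $\theta$ is strictly decreasing on $(-\infty,h_*]$, and
\begin{equation}\label{3.9}
\theta(h)\ge c\,(h_*-h)^{\frac{d+2}{d-2}},\quad\text{for }h_*-1\le h<h_*.
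\end{equation}
\end{theorem}

\begin{proof}
Let $\theta_n(a)$ be the probability that $0$ is connected to $S_n$ in $\{\phi\ge a\}$. It is a smooth function of $a$, and it decreases to $\theta(a)$ as $n\to\infty$. We use the exploration of \cite{DRT} in $\Lambda=B(0,n)$. Choose $U$ uniformly in $\{1,\dots,n\}$ and reveal the field on $S_U$. Then keep revealing the sites of $\Lambda$ that are adjacent to a revealed site where $\phi\ge a$. Every path from $0$ to $S_n$ meets $S_U$, so the event is determined.

A site at distance $j\ge2$ from $S_U$ is revealed only if one of its $2d$ neighbors is connected to distance $j-1$ in $\{\phi\ge a\}$. For a given site, each distance arises for at most two values of $U$. The revealment is thus at most
\[
\delta_n(a)=\frac3n+\frac{4d}n\sum_{j=1}^n\theta_j(a),
\]
which tends to $4d\,\theta(a)$. Also $1-\theta_n(a)\ge\IP[\phi(0)<h]$ for $a\ge h$. Integrating (\ref{3.2}) gives
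\[
\theta_n(h)-\theta_n(h')\ge c\,\IP[\phi(0)<h]\int_h^{h'}\theta_n(a)\,\delta_n(a)^{-\gamma}\,da.
\]
Since $\theta(a)>0$ for $a<h_*$, Fatou's lemma yields (\ref{3.8}).

For $h_*-1\le h<h_*$, set $M(h)=\int_h^{h_*}\theta(a)^{1-\gamma}da>0$. By (\ref{3.8}) we have $\theta\ge cM$. Hence $-M'\ge c\,M^{1-\gamma}$, that is, $-(M^\gamma)'\ge c$, almost everywhere. It follows that $M(h)^\gamma\ge c\,(h_*-h)$, which gives (\ref{3.9}).
\end{proof}

\section{Dead cores}

We turn to the variational problem (\ref{0.3}). The main result is the criterion in Theorem \ref{theo4.2}. No smoothness of $\eta$ at $b$ is known, so we avoid the Euler--Lagrange equation and only compare energies. The comparisons are in the spirit of De Giorgi's method and of the non-degeneracy estimates for free boundaries, see \cite{AP}.

\medskip
Throughout this section $d\ge3$, $b>0$, and
\begin{equation}\label{4.1}
\begin{array}{l}
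\text{$\eta:[0,\infty)\to[0,1]$ is non-increasing and right-continuous,}\\
\text{positive on $[0,b)$ and zero on $[b,\infty)$.}
\end{array}
\end{equation}
This covers both (\ref{0.4}) and (\ref{0.5}). We set $\vartheta(t)=\eta(b-t)$ for $0\le t\le b$, a non-decreasing function. For $0<\rho<\eta(0)$ we write $\cM_\rho$ for the set of minimizers of (\ref{0.3}). We call {\it admissible} the functions that satisfy the constraints in (\ref{0.3}). Euclidean balls are denoted by $B_s(z)$.

\begin{lemma}\label{lem4.1}
The set $\cM_\rho$ is not empty, $J(\rho)>0$, and every sequence in $\cM_\rho$ has a subsequence converging a.e.\ to an element of $\cM_\rho$. Each $f\in\cM_\rho$ satisfies $0\le f\le b$, is superharmonic, is smaller than $b$ outside $D$, and tends to $0$ at infinity. Moreover,
\begin{equation}\label{4.2}
\int_D\eta(f)\,dz=\rho\,|D|,
\end{equation}
and for every $\wt f\ge f$ in $D^1(\IR^d)$,
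\begin{equation}\label{4.3}
\cE(\wt f)-\cE(f)\ge\frac{J(\rho)}{4|D|}\int_D\big(\eta(f)-\eta(\wt f)\big)\,dz.
\end{equation}
\end{lemma}

\begin{proof}
The first claims are as in Theorem 2 of \cite{SzC1}. The function $\eta$ is lower semicontinuous, so by Fatou's lemma admissibility passes to a.e.\ limits. This gives existence and compactness. The function $0$ is not admissible, so $J(\rho)>0$.

Comparing $f$ with $f\wedge b$ shows that $f\le b$. Adding a non-negative test function preserves admissibility, so $f$ is superharmonic. Outside $D$ it is harmonic, by comparison with harmonic replacements in balls. Hence it tends to $0$ at infinity, and it is smaller than $b$ outside $D$. If (\ref{4.2}) failed, the harmonic replacement in any small ball would be admissible. Then $f$ would be harmonic on $\IR^d$, hence zero, which is impossible.

To prove (\ref{4.3}), write $\int_D\eta(\wt f)\,dz=\rho'|D|$, so that $\rho'\le\rho$. Define $r\ge1$ by $r^d=(1-\rho')/(1-\rho)$. Then
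\[
\int_D\big(1-\eta(\wt f(rz))\big)\,dz=r^{-d}\int_{rD}\big(1-\eta(\wt f)\big)\,dz\ge(1-\rho)\,|D|,
\]
so $\wt f(r\,\cdot)$ is admissible. Its energy is $r^{2-d}\cE(\wt f)$. Therefore
\[
\cE(\wt f)\ge r^{d-2}J(\rho)\ge(1+\rho-\rho')^{1/3}J(\rho)\ge\big(1+\tfrac14(\rho-\rho')\big)J(\rho).\qedhere
\]
\end{proof}

From now on we use the lower semicontinuous version of $f\in\cM_\rho$, and we write $w=b-f$. Then $0\le w\le b$, $\eta(f)=\vartheta(w)$, and $w(z)$ is at most the average of $w$ over any ball centered at $z$.

\begin{theorem}\label{theo4.2}
{\rm i)} Assume that $\int_0^b\eta^{-1/2}ds<\infty$. Then for every $r<1$ there is $\rho_1>0$ such that, for $0<\rho<\rho_1$, all $f\in\cM_\rho$ are equal to $b$ on $rD$.

\smallskip\noindent
{\rm ii)} Assume that $\int_0^b\eta^{-1/2}ds=\infty$. Then $|\{f=b\}|=0$ for all $0<\rho<\eta(0)$ and $f\in\cM_\rho$.
\end{theorem}

\begin{proof}
i) Let $\rho\le\eta(0)/2$ and $f\in\cM_\rho$. Since $J(\rho)\ge J(\eta(0)/2)$, (\ref{4.3}) provides $\lambda>0$, depending only on $d$ and $\eta$, such that
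\begin{equation}\label{4.4}
\lambda\int_D\big(\eta(f)-\eta(\wt f)\big)\,dz\le\int|\nabla\wt f|^2dz-\int|\nabla f|^2dz,\quad\text{for all }\wt f\ge f.
\end{equation}
For $0<t\le b$ set $s(t)=2^{2+d/2}\,t\,(\lambda\vartheta(t/4))^{-1/2}$. We claim that
\begin{equation}\label{4.5}
\text{if $B_{s(t)}(z)\subseteq D$ and $w\le t$ on $B_{s(t)}(z)$, then $w(z)\le t/2$.}
\end{equation}
Write $s=s(t)$. Let $\zeta$ be the radial function that vanishes on $B_{s/2}(z)$ and increases linearly to $1$ on $\partial B_s(z)$. We replace $w$ by $w\wedge t\zeta$ in $B_s(z)$. As $w\le t$ in this ball, the result is of the form $b-\wt f$ with $\wt f\ge f$ in $D^1(\IR^d)$. Moreover $\wt f=b$ on $B_{s/2}(z)$. By (\ref{4.4}),
\[
\lambda\,\vartheta(t/4)\,\big|\{w\ge t/4\}\cap B_{s/2}(z)\big|\le4t^2s^{-2}\,|B_s(z)|.
\]
By the choice of $s$, the set $\{w\ge t/4\}$ fills at most a quarter of $B_{s/2}(z)$. The average of $w$ on this ball is then at most $t/2$, and (\ref{4.5}) follows.

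Since $\vartheta$ is non-decreasing, $s(t)\le c\,\lambda^{-1/2}\int_{t/8}^{t/4}\vartheta^{-1/2}$. So we can fix $t>0$, independently of $\rho$, such that
\begin{equation}\label{4.6}
\sum_{k\ge0}s(2^{-k}t)\le\frac{1-r}2.
\end{equation}
For any $0<\sigma\le b$ the constraint gives $\int_Dw\,dz\le(\sigma+b\rho/\vartheta(\sigma))\,|D|$. Hence $\int_Dw\,dz\to0$ as $\rho\to0$, uniformly over $\cM_\rho$. By the mean value inequality, $w\le t$ on $\frac{1+r}2D$ when $\rho$ is small.

By (\ref{4.5}), if $w\le2^{-k}t$ on a cube $r'D\subseteq D$, then $w\le2^{-k-1}t$ on $(r'-s(2^{-k}t))D$. In view of (\ref{4.6}), induction on $k$ shows that $w=0$ on $rD$.

\medskip
ii) Suppose that $Z=\{w=0\}$ has positive measure for some $f\in\cM_\rho$. We show that the integral converges. In this part $C$ may depend on $f$ and $\eta$.

The first step is a converse to (\ref{4.4}): for all $\wt f\in D^1(\IR^d)$ with $0\le\wt f\le f$,
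\begin{equation}\label{4.7}
\cE(f)-\cE(\wt f)\le Cm,\quad\text{where }m=\int_D\big(\eta(\wt f)-\eta(f)\big)\,dz.
\end{equation}
It suffices to treat small $m$, because the left side is at most $\cE(f)$. We have $Z\subseteq D$, so by (\ref{4.2}) the function $\eta(f)$ is not a.e.\ constant on $D$. Hence there is a smooth vector field $X$, with compact support in the interior of $D$, such that $\int\eta(f)\,{\rm div}X\,dz=-2$. For small $m$ the map $T={\rm Id}+mX$ is a diffeomorphism that preserves $D$, and
\[
\int_D\eta(\wt f\circ T^{-1})\,dz=\int_D\eta(\wt f)\det DT\,dz\le\rho|D|+m-2m+Cm^2\le\rho|D|.
\]
Thus $\cE(f)\le\cE(\wt f\circ T^{-1})\le(1+Cm)\,\cE(\wt f)$, and (\ref{4.7}) follows.

By the Lebesgue density theorem, there is $s_0>0$ such that for all $s\le s_0$,
\begin{equation}\label{4.8}
\big|\big\{z:\ |Z\cap B_s(z)|\ge\tfrac23|B_s(z)|\big\}\big|\ge\tfrac12|Z|.
\end{equation}
Fix $0<t\le b/2$. Set $s=\min\{s_0,\ t\,\vartheta(t)^{-1/2}\}$ and $A_t=\{t/2<w<t\}$. We will show that
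\begin{equation}\label{4.9}
|A_t|\ge s/C.
\end{equation}
Given $z\in\IR^d$, let $\zeta$ be equal to $1$ on $B_s(z)$ and to $0$ outside $B_{2s}(z)$, with $0\le\zeta\le1$ and $|\nabla\zeta|\le1/s$. We apply (\ref{4.7}) to $\wt f=b-(w\vee t\zeta)$, for which $m\le\vartheta(t)|B_{2s}(z)|$. This gives
\begin{equation}\label{4.10}
\int_{B_s(z)\cap\{w<t\}}|\nabla w|^2\le\big(t^2s^{-2}+C\vartheta(t)\big)\,|B_{2s}(z)|\le C\,t^2s^{d-2}.
\end{equation}
Let $q=\min\{1,(2w/t-1)_+\}$. Outside $A_t$ this function takes only the values $0$ and $1$, and $|\nabla q|=\frac2t|\nabla w|\,1_{A_t}$ a.e. Let $\bar q(z)$ and $\alpha(z)$ be the averages of $q$ and of $1_{A_t}$ over $B_s(z)$. Set $Y=\{\frac13<\bar q<\frac23\}$. For $z\in Y$, the Poincar\'e and Cauchy--Schwarz inequalities together with (\ref{4.10}) give
\[
\frac{1-\alpha(z)}3\le\frac1{|B_s(z)|}\int_{B_s(z)}|q-\bar q(z)|\le\frac{c\,s}{|B_s(z)|}\int_{B_s(z)}|\nabla q|\le C\,\alpha(z)^{1/2}.
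\]
So $\alpha\ge1/C$ on $Y$, and $|A_t|=\int\alpha\,dz\ge|Y|/C$.

The function $\min\{\frac13,(\frac23-\bar q)_+\}$ has compact support, since $w$ tends to $b$ at infinity. Its gradient is at most $(c/s)1_Y$. It equals $\frac13$ on the set in (\ref{4.8}). The $L^1$ Sobolev inequality therefore gives $|Y|\ge c\,s\,|Z|^{(d-1)/d}$, and (\ref{4.9}) follows.

Now let $t_k=2^{-k}b$ for $k\ge1$. The sets $A_{t_k}$ are disjoint subsets of the bounded set $\{f>b/2\}$. By (\ref{4.9}) the series $\sum_kt_k\vartheta(t_k)^{-1/2}$ converges. Its $k$-th term bounds $\int_{t_k}^{2t_k}\vartheta^{-1/2}$, so $\int_0^b\eta^{-1/2}ds<\infty$.
\end{proof}

We complement the theorem with the regime of small excess. For interlacements this is treated in Theorem 3 of \cite{SzC1}.

\begin{proposition}\label{prop4.3}
Assume that $\eta(s)-\eta(s')\ge\kappa\,(s'-s)$ for some $\kappa>0$ and all $0\le s\le s'\le b/2$. If $\rho$ is close enough to $\eta(0)$, then $f\le b/2$ a.e.\ for all $f\in\cM_\rho$.
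\end{proposition}

\begin{proof}
Here $C$ depends only on $d$, $b$, $\kappa$. Fix $\zeta\ge0$ in $C^\infty_c$ with $\zeta=1$ on $D$. Small multiples of $\zeta$ show that $J(\rho)\to0$ as $\rho\uparrow\eta(0)$. Set $\mu(t)=|\{f>t\}|$. By the Sobolev inequality, $\mu(b/4)\to0$ uniformly over $f\in\cM_\rho$. We may thus assume that $\mu(b/4)\le\min\{1,\kappa b/4\}$ and $J(\rho)\le1$.

Let $t\ge b/4$, and replace $f$ by $(f\wedge t)+\kappa^{-1}\mu(t)\zeta$. This raises $\int_D\eta(f)\,dz$ by at most $\mu(t)$ on $\{f>t\}$. It lowers it by at least $\mu(t)$ on $D\cap\{f\le b/4\}$, and does not raise it elsewhere. The new function is thus admissible, and comparing energies gives $\cE((f-t)_+)\le C\mu(t)$. By the Sobolev inequality,
\[
(t'-t)^2\,\mu(t')^{\frac{d-2}d}\le C\,\mu(t),\quad\text{for }t'>t\ge b/4.
\]
The numbers $\mu_k=\mu(b/2-2^{-k-2}b)$ therefore satisfy $\mu_{k+1}\le C^{k+1}\mu_k^{d/(d-2)}$. They tend to $0$ as soon as $\mu_0$ is small enough, and then $\mu(b/2)=0$.
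\end{proof}

\section{The conditioned field and the droplet}

In this last section we show that the minimizers describe the field conditioned on $\cA_N$, and we deduce the main result, Theorem \ref{theo5.3}. The use of isoperimetry for Gaussian large deviations is classical, see \cite{Led}. It leads us to study all perturbations of energy $O(N^{d-2})$ of a typical configuration.

\medskip
We fix $d\ge3$ and $h<h_*$, and take $b,\eta$ as in (\ref{0.4}). Let $(Q_j)_{j\ge1}$ be any sequence of cubes in $D$ that includes all those with rational corners. We set
\begin{equation}\label{5.1}
\|q\|_*=\sum_j2^{-j}\Big|\int_{Q_j}q\,dz\Big|,\qquad m_N=[1_{\cC_N}]_N.
\end{equation}
On bounded subsets of $L^2(D)$ the norm $\|\cdot\|_*$ metrizes weak convergence.

Let $L=\lfloor N^{1/(2d)}\rfloor$ and $\ve=2^{-k}b$, with $k\ge2$. We let $\cG_N$ be the event that $\|[\phi]_N\|_*\le\ve$ and that, for each level $a\in\{h+\ve,h+2\ve,\dots,h_*-\ve\}$,
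\begin{equation}\label{5.2}
\begin{array}{l}
\text{${\rm Exist}(x,L,a)$ and ${\rm Unique}(x,2L,a)$ hold for all $x\in B(0,3N)$,}\\[0.5ex]
\text{and }\big\|[1_{\cC^a_\infty}]_N-\theta(a)\big\|_*\le\ve.
\end{array}
\end{equation}
For fixed $k$ we have $\IP[\cG_N]\to1$, by (\ref{1.5}) and the ergodic theorem. We can therefore let $k=k_N$ tend to infinity so slowly that, for large $N$,
\begin{equation}\label{5.3}
\IP[\cG_N]\ge\tfrac12\qquad\text{and}\qquad\ve^{-2}\le N^{1/6}.
\end{equation}

\begin{proposition}\label{prop5.1}
Along a sequence $N\to\infty$, let $\wt\phi=\wt\phi^N\in\cG_N$ and $F=F^N\in\cH$ be such that $N^{2-d}I(F)\to s<\infty$. Define $\cC_N$ and $m_N$ from the configuration $\phi=\wt\phi-F$. Then there are $f,\wt f\in D^1(\IR^d)$ with $\wt f\ge0$, and $m\in L^2(D)$, such that along a subsequence $\|[\phi]_N+f\|_*\to0$ and $\|m_N-m\|_*\to0$, and such that
\begin{equation}\label{5.4}
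\cE(\wt f)+\cE(f-\wt f)\le s,\qquad m\ge\eta(\wt f)\ \text{ a.e.\ on $D$.}
\end{equation}
\end{proposition}

\begin{proof}
Call $x\in\IZ^d$ {\it regular} if $|F(y)-F(x)|\le\ve$ for all $y\in B(x,6L)$. If $x$ is not regular, then by the Cauchy--Schwarz inequality along a path, the squared increments of $F$ in $B(x,6L)$ add up to at least $\ve^2/(6dL)$. Since $L^{d+1}\le N^{2/3}$, it follows from (\ref{5.3}) that
\begin{equation}\label{5.5}
\text{the number of irregular sites is at most }c\,L^{d+1}\ve^{-2}I(F)=o(N^{d-1}).
\end{equation}

For $x\in B(0,3N)$ choose a cluster $\Gamma_x$ of $\{\wt\phi\ge h_*-\ve\}\cap B(x,L)$ with diameter at least $L/5$. The role of the bubble set is played by
\[
V=\{x:\ |x|<2N,\ \Gamma_x\not\subseteq\cC_N\}.
\]
We claim that
\begin{equation}\label{5.6}
\begin{array}{l}
\text{if $y$ is regular, $F(y)\le b-2\ve$, and $x$ is a neighbor of $y$,}\\
\text{then $x\in V$ if and only if $y\in V$.}
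\end{array}
\end{equation}
We may assume $|y|\le2N$. On $B(y,6L)$ we have $F\le b-\ve$, so there $\wt\phi\ge h_*-\ve$ implies $\phi\ge h$. If $z,z'\in B(y,2L)$ are neighbors, the event ${\rm Unique}(z,2L,h_*-\ve)$ connects $\Gamma_z$ and $\Gamma_{z'}$ within $B(y,6L)$. So all the $\Gamma_z$, $z\in B(y,2L)$, lie in a single cluster of $\{\phi\ge h\}$. This proves (\ref{5.6}) when $|x|,|y|<2N$. Otherwise $y$ is within distance $1$ of $S_{2N}$. Some of these $\Gamma_z$ then lie inside $S_{2N}$ and some lie outside, so the cluster meets $S_{2N}$, and neither $x$ nor $y$ is in $V$.

We now raise $F$ on the bubbles:
\begin{equation}\label{5.7}
\wt F=F\vee(b-2\ve)\ \text{ on $V$},\qquad\wt F=F\vee0\ \text{ outside $V$.}
\end{equation}
If the two endpoints of an edge are both in $V$, or both outside $V$, the increment of $\wt F$ lies between $0$ and the increment of $F$. Suppose that exactly one endpoint is in $V$ and that both are regular. By (\ref{5.6}), $F>b-2\ve$ at both endpoints, so $\wt F=F$ there, and the same conclusion holds. On the remaining edges, which number $o(N^{d-1})$ by (\ref{5.5}), the increments of $\wt F$ and of $F\vee0$ differ by at most $b$. We can thus write $\nabla_i\wt F=R_i+R_i'$, where $R_i$ lies between $0$ and $\nabla_iF$, and
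\begin{equation}\label{5.8}
R_i^2+(\nabla_iF-R_i)^2\le(\nabla_iF)^2,\qquad\sum_{x,i}|R'_i(x)|=o(N^{d-1}).
\end{equation}

By the Sobolev inequality, $[F]_N$ and $[\wt F]_N$ are bounded in $L^{2d/(d-2)}(\IR^d)$. By (\ref{5.8}) their total variations are bounded on compact sets. Along a subsequence they converge in $L^1_{\rm loc}$ and a.e.\ to functions $f$ and $\wt f\ge0$. We may also assume that $m_N$ converges weakly in $L^2(D)$ to some $m$. Since $\|[\wt\phi]_N\|_*\le\ve$, we have $\|[\phi]_N+f\|_*\to0$.

The difference quotients $N[\nabla_iF]_N$ and $N[\nabla_i\wt F]_N$ converge to $\partial_if$ and $\partial_i\wt f$ as distributions. By (\ref{5.8}), $N[R_i']_N\to0$ in $L^1(\IR^d)$. Hence $N[R_i]_N$ and $N[\nabla_iF-R_i]_N$, which are bounded in $L^2(\IR^d)$, converge weakly to $\partial_i\wt f$ and $\partial_i(f-\wt f)$. The first inequality in (\ref{5.4}) now follows from (\ref{5.8}) and lower semicontinuity.

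For the second one, fix $a\in(h,h_*)$ such that $(a-h)/b$ is a dyadic rational. For large $N$ it is one of the levels in (\ref{5.2}). Let $x\in D_N$ be a regular site with $\wt F(x)<a-h-2\ve$ that lies in an infinite cluster of $\{\wt\phi\ge a\}$. By (\ref{5.7}) we have $x\notin V$, so $\Gamma_x\subseteq\cC_N$. The event ${\rm Unique}(x,2L,a)$ connects $x$ to $\Gamma_x$ in $\{\wt\phi\ge a\}\cap B(x,4L)$. This set is contained in $\{\phi\ge h\}$, because $F\le a-h$ on $B(x,4L)$. Hence $x\in\cC_N$.

The irregular sites have vanishing density, and $[\wt F]_N\to\wt f$ a.e. With the second line of (\ref{5.2}) we obtain $\int_Em\,dz\ge\theta(a)|E|$ for every measurable $E\subseteq D\cap\{h+\wt f<a\}$. As $a$ ranges over a dense set, $m\ge\eta(\wt f)$ a.e.\ on $D$.
\end{proof}

\begin{theorem}\label{theo5.2}
Let $d\ge3$, $h<h_*$ and $0<\rho<\theta(h)$. Then
\begin{equation}\label{5.9}
\lim_N\ N^{2-d}\log\IP[\cA_N]=-J(\rho),
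\end{equation}
and for every $\sigma>0$,
\begin{equation}\label{5.10}
\limsup_N\ N^{2-d}\log\IP\Big[\inf_{f\in\cM_\rho}\big(\|[\phi]_N+f\|_*+\|m_N-\eta(f)\|_*\big)\ge\sigma\ \Big|\ \cA_N\Big]<0.
\end{equation}
\end{theorem}

\begin{proof}
The lower bound in (\ref{5.9}) is obtained by a shift of the field, as in \cite{Sz15}. Let $f\in\cM_\rho$, and let $\zeta\in C^\infty_c$ be equal to $1$ on $D$. For $t>0$ we have $\theta(h+f+t)\le\eta(f)$. By Theorem \ref{theo3.2} the inequality is strict on $\{f<b\}$, and by (\ref{4.2}) this set has positive measure in $D$. Now approximate $f+t\zeta$ by test functions, in energy and a.e. As $\theta=\inf_n\theta_n$ is upper semicontinuous, we obtain $f'\in C^\infty_c$, with $\cE(f')$ as close to $J(\rho)$ as we wish, and then $n\ge1$, such that
\[
\int_D\theta_n(h+f')\,dz<\rho\,|D|.
\]
Let $F=f'(\cdot/N)$, and let $\wt\IP$ be the law of $\phi-F$. For $N>n$, each site of $D_N\cap\cC_N$ is connected to distance $n$. Since $\theta_n$ is continuous, the $\wt\IP$-mean of $|D_N\cap\cC_N|/|D_N|$ has an upper limit smaller than $\rho$. By Markov's inequality, $\liminf_N\wt\IP[\cA_N]>0$. By (\ref{1.3}), $N^{2-d}\log(d\wt\IP/d\IP)$ converges to $\cE(f')$ in $\wt\IP$-probability. Hence $\liminf_NN^{2-d}\log\IP[\cA_N]\ge-\cE(f')$, and the lower bound follows.

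For the upper bounds, let $\cB_N$ be either $\cA_N$ or its intersection with the event in (\ref{5.10}). By (\ref{1.4}) and (\ref{5.3}), $\IP[\cB_N]\le\exp\{-s_NN^{d-2}\}$ for large $N$, where
\[
s_N=\inf\big\{N^{2-d}I(F):\ F\in\cH,\ (\cG_N-F)\cap\cB_N\ne\emptyset\big\}.
\]
Suppose that $s=\liminf_Ns_N\le J(\rho)$. We apply Proposition \ref{prop5.1} to a sequence $\wt\phi-F\in\cB_N$ with $N^{2-d}I(F)\to s$. Since $\cB_N\subseteq\cA_N$,
\begin{equation}\label{5.11}
\int_D\eta(\wt f)\,dz\le\int_Dm\,dz\le\rho\,|D|.
\end{equation}
So $\wt f$ is admissible. Then (\ref{5.4}) forces $s=J(\rho)$ and $f=\wt f\in\cM_\rho$. With the choice $\cB_N=\cA_N$, this completes the proof of (\ref{5.9}).

Moreover, by (\ref{4.2}) there is equality in (\ref{5.11}), so $m=\eta(f)$. Along a subsequence we thus have $\|[\phi]_N+f\|_*+\|m_N-\eta(f)\|_*\to0$. This is impossible for the second choice of $\cB_N$. In that case $\liminf_Ns_N>J(\rho)$, and (\ref{5.10}) follows from (\ref{5.9}).
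\end{proof}

We say that a sequence of events is {\it overwhelming} if their complements have probability at most $\exp\{-\kappa N^{d-2}\}$ under $\IP[\,\cdot\,|\,\cA_N]$, for some $\kappa>0$ and all large $N$. Here is the main result.

\begin{theorem}\label{theo5.3}
Let $h<h_*$.

\smallskip\noindent
{\rm i)} Assume that $d\ge7$, or more generally that $d\ge3$ and (\ref{0.7}) holds. For every $r\in(0,1)$ there is $\rho_1>0$ such that, for $0<\rho<\rho_1$ and $\sigma>0$, the events
\begin{equation}\label{5.12}
\Big\{|\cC_N\cap rND|\le\sigma N^d\ \text{ and }\ \Big|\frac1{|rD|}\int_{rD}[\phi]_N\,dz+h_*-h\Big|\le\sigma\Big\}
\end{equation}
are overwhelming.

\smallskip\noindent
{\rm ii)} Let $d\ge3$. Assume that $\rho$ is close enough to $\theta(h)$, or that (\ref{0.7}) fails. Then for every cube $Q\subseteq D$ of positive volume there is $\sigma>0$ such that the events $\{|\cC_N\cap NQ|\ge\sigma N^d\}$ are overwhelming.
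\end{theorem}

\begin{proof}
i) By (\ref{3.9}), $\eta(b-t)^{-1/2}\le c\,t^{-\frac{d+2}{2(d-2)}}$ for small $t>0$. The exponent $\frac{d+2}{2(d-2)}$ is smaller than $1$ when $d\ge7$, so (\ref{0.7}) holds. By Theorem \ref{theo4.2} i), for small $\rho$ every $f\in\cM_\rho$ satisfies $f=b$ and $\eta(f)=0$ on $rD$. We choose $Q_1=rD$ in (\ref{5.1}). Since $N^{-d}|\cC_N\cap rND|$ and $\int_{rD}m_N\,dz$ differ by $O(1/N)$, the claim follows from (\ref{5.10}).

\smallskip
ii) By (\ref{3.8}) the assumption of Proposition \ref{prop4.3} holds. By that proposition, or by Theorem \ref{theo4.2} ii), every $f\in\cM_\rho$ is a.e.\ smaller than $b$. By the compactness in Lemma \ref{lem4.1} and Fatou's lemma, the infimum of $\int_Q\eta(f)\,dz$ over $\cM_\rho$ is attained, and hence it is positive. We conclude with (\ref{5.10}) and $Q_1=Q$.
\end{proof}

\begin{remark}\label{rem5.4}\rm
1) We have not shown that droplets form for the free field when $3\le d\le6$. By Theorem \ref{theo5.3} this is equivalent to the integrability of $\theta^{-1/2}$ at $h_*$. For $d=6$ the bound (\ref{3.9}) is exactly borderline. On the cable graph the density of the infinite cluster vanishes linearly, see \cite{DPR}. So by Theorem \ref{theo4.2} the corresponding variational problem has dead cores in every dimension $d\ge3$.

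\smallskip\noindent
2) For random interlacements, Theorem \ref{theo4.2} shows that the minimizers in \cite{SzBubble} reach the value $\sqrt{u_*}-\sqrt u$ on a set of positive measure, for $\nu$ close to $1$, if and only if $\int_0^{u_*}\theta^{\rm RI}(a)^{-1/2}da<\infty$. We have not proved that this integral converges. The argument of Section 3 uses the Gaussian structure in an essential way.

\smallskip\noindent
3) The droplet in (\ref{5.12}) is a region where $\cC_N$ has vanishing density. Our estimates do not decide whether $\cC_N$ avoids this region altogether. We also do not know whether a single value of $\rho$ separates the two regimes of Theorem \ref{theo5.3}. \hfill$\square$
\end{remark}

\end{document}
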